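\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\KK}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\fa}{\mathfrak a}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Bubbling for the NLS with the combined terms]{Bubbling above the threshold for the 3D radial NLS with the combined terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the concentration rate of radial one-bubble solutions of
\[ iu_t+\Delta u=-|u|^4u+|u|^2u\quad\text{in }\R^3. \]
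The cubic term is known to have no effect on the scattering threshold. We show that it governs the dynamics above the threshold: the bubble acts on the rest of the solution as a linear point interaction of strength $\sqrt3\pi/8$. Every global, $H^1$-bounded solution with data in $H^2\cap L^1$ which stays near one bubble has scale $\la(t)$ with $t^3\la(t)\to|\widehat{u_+}(0)|^2/(3\sqrt3\pi^5)$, where $u_+$ is its radiation. No smallness of $u_+$ is required. At a finite blow-up time $T_+$ one has $\la(t)\lesssim T_+-t$. Both cases occur for $C_c^\infty$ data with energy arbitrarily close to the threshold.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about radial solutions of
\begin{equation}\label{NLS}
iu_t+\Delta u=F(u):=-|u|^4u+|u|^2u,\qquad u(0)=u_0,\qquad x\in\R^3.
\end{equation}
The flow conserves the $L^2$ norm and the energy
\[ E(u)=\int_{\R^3}\Big(\frac12|\nabla u|^2-\frac16|u|^6+\frac14|u|^4\Big)dx. \]
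We label the ground states of $-\Delta Q=|Q|^4Q$ by the coefficient $q$ of their tail:
\[ Q_q(x)=\frac{q}{\sqrt{\la^2+|x|^2}},\qquad \la=\frac{|q|^2}{\sqrt3},\qquad q\in\C\setminus\{0\}. \]
Let $m=\frac13\|\nabla Q_q\|_{L^2}^2$. This number does not depend on $q$.

Combined power nonlinearities were studied systematically by Tao, Visan and Zhang \cite{TVZ}. Miao, Xu and Zhao \cite{MXZ} proved that radial solutions of \eqref{NLS} with $E<m$ either scatter or blow up in finite time. Ardila, Murphy and Zheng \cite{AMZ} extended this to $E=m$. The value $m$ is also the threshold of the purely quintic equation, by Kenig and Merle \cite{KM} and, without symmetry, by the recent work of Su and Zhao \cite{SZ}. Thus the cubic term cannot be seen in the threshold.

For the quintic equation, the next step was taken by Duyckaerts and Merle \cite{DM} and by Nakanishi and Roy \cite{NR}. At and slightly above the threshold there is a third kind of solution, which stays near the family $\{Q_q\}$. Solutions of this kind with a varying scale were constructed by Ortoleva and Perelman \cite{OP} in infinite time and by Schmid \cite{Sch} in finite time. These are constructions of particular solutions. They do not say how an arbitrary solution near the family behaves.

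Equation \eqref{NLS} has no ground state of its own \cite{MXZ}, so it is not clear what replaces this third alternative. We show that a bubble can persist, that it must then concentrate, and that it does so according to an explicit law. The law involves the constant
\[ \alpha=\frac{\sqrt3\,\pi}{8},\qquad\text{for which}\qquad \frac14\int_{\R^3}|Q_q|^4dx=2\pi\alpha|q|^2. \]
Our first result applies to all solutions which stay near one bubble. We write $\widehat f(0)=\int f\,dx$.

\begin{theorem}\label{T1}
For every $E_0>0$ there is $\eps_0>0$ with the following property. Let $u_0\in H^2(\R^3)$ be radial, and let $u$ be the solution of \eqref{NLS} on its maximal forward interval $[0,T_+)$. Suppose that $\sup_t\|u(t)\|_{H^1}\le E_0$ and that
\begin{equation}\label{tube}
\inf_{q\ne0}\ \sup_{x}\,|x|^{1/2}|u(t,x)-Q_q(x)|\le\eps_0\qquad\text{for all $t$ near $T_+$}.
\end{equation}
Then there is a $C^1$ function $q(t)$, defined near $T_+$, such that the following hold.
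\begin{enumerate}
\item[\rm(a)] Let $T_+=\infty$ and $u_0\in L^1$. Then $e^{-it\Delta}u(t)$ converges in $H^s$, $0\le s<1$, to some $u_+\in H^1$ with continuous Fourier transform. Moreover $\|u(t)-Q_{q(t)}\|_{L^\infty}\lesssim t^{-3/2}$, and
\begin{equation}\label{law}
\lim_{t\to\infty}\,(4\pi it)^{3/2}q(t)=\frac{\widehat{u_+}(0)}{\alpha}.
\end{equation}
In particular
\[ \lim_{t\to\infty}t^3\la(t)=\frac{|\widehat{u_+}(0)|^2}{3\sqrt3\,\pi^5},\qquad
\lim_{t\to\infty}\frac{t^{3/2}}{\|u(t)\|_{L^\infty}}=\frac{|\widehat{u_+}(0)|}{3\pi^{5/2}}. \]
\item[\rm(b)] Let $T_+<\infty$. Then $\|u(t)-Q_{q(t)}\|_{L^\infty}$ stays bounded and $\la(t)\lesssim T_+-t$.
\end{enumerate}
\end{theorem}

Condition \eqref{tube} holds if $u(t)$ is close enough to the family $\{Q_q\}$ in $\dot H^1$. It also holds if $u(t)$ is asymptotically the sum of one bubble and a free wave of any size.

Our second result shows that both cases occur, and that near the threshold the bubble follows a linear equation for all times. Fix a smooth function $\chi(r)$ with $0\le\chi\le1$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Let $\mathcal H$ be the space of radial functions in $C_c^\infty(\R^3\setminus\{0\})$. For $h\in\mathcal H$ put $\gamma_h(t)=\psi(t,0)$, where
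\begin{equation}\label{Robin}
i\psi_t+\psi_{rr}=0\quad(r>0),\qquad \psi_r(t,0)=\alpha\psi(t,0),\qquad \psi(0,r)=\chi(r)+rh(r).
\end{equation}

\begin{theorem}\label{T2}
There is a fixed $H\in\mathcal H$ with the following property. For every $h\in\mathcal H$ and every small $\delta>0$ there is a real $\beta=O(\delta)$ such that the solution with data
\begin{equation}\label{data}
u_0=\chi Q_\delta+\delta h+\beta H(\cdot/\la_0),\qquad \la_0=\delta^2/\sqrt3,
\end{equation}
satisfies $E(u)=m+O(\delta^2)$ and, uniformly on $[0,T_+)$ as $\delta\to0$,
\begin{equation}\label{lin}
\|u(t)-Q_{q(t)}\|_{\dot H^1}\lesssim\delta,\qquad |q(t)-\delta\gamma_h(t)|\le o(\delta)\jb{t}^{-3/2}.
\end{equation}
\begin{enumerate}
\item[\rm(a)] For a dense set of $h\in\mathcal H$ one has $\inf_{t\ge0}\jb t^{3/2}|\gamma_h(t)|>0$. For such $h$ and small $\delta$, the solution is global forward in time and $\widehat{u_+}(0)\ne0$.
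\item[\rm(b)] For every small $\delta$ there are $h$, in a fixed compact family, and $\beta$ as above for which $T_+<\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The solutions in Theorem \ref{T2}(a) are global, bounded in $H^1$, and do not scatter in $H^1$. Hence the dichotomy of \cite{MXZ,AMZ} fails below every energy level larger than $m$. The solutions in Theorem \ref{T2}(b) blow up with bounded $H^1$ norm.
\end{remark}

\begin{remark}
We do not prove the soliton resolution conjecture for \eqref{NLS}. Closeness to one bubble is a hypothesis in Theorem \ref{T1}, and we use radial symmetry throughout. We also do not prove that $\beta$ is unique, or that the remainder converges to the free wave in $\dot H^1$.
\end{remark}

Let us describe the proof. Outside the bubble, $ru$ looks like a solution of the free equation on the half-line with boundary value $q(t)$. The main step, Proposition \ref{P:core}, shows that the bubble imposes the boundary condition in \eqref{Robin}. We prove it by a compactness argument in supremum norms. The limit is an entire solution of the linearized equation without incoming waves. We show that such a solution is stationary, and its solvability condition yields $\alpha$. No regularity of the scale is assumed beyond what modulation gives.

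Several ideas have earlier sources. Point interactions arise as limits of resonant linear potentials \cite{AGHH}, and their dynamics reduces to an Abel equation for the charge \cite{ADFT}. A half-derivative law for the scale of a bubble appears in the work of del Pino, Musso and Wei \cite{dPMW} on the heat equation. Jendrej, Lawrie and Rodriguez \cite{JLR} showed that the radiation determines the scale for wave maps. We use a doubling argument as in \cite{PQS} and an operator Wiener lemma as in \cite{Bec}. For the absence of embedded eigenvalues at NLS ground states see \cite{Kim}. We give a direct proof of the case needed here.

\section{Preliminaries}

\subsection{Notation and local theory}
We write $r=|x|$ and $\jb y=(1+y^2)^{1/2}$. The spaces $L^p_r$ are taken on $(0,\infty)$ with respect to $dr$. For radial $f$ we use the standard inequalities
\begin{equation}\label{rad}
\sup r^{1/2}|f|+\|f\|_{L^2_r}+\|rf_r\|_{L^2_r}\lesssim\|\nabla f\|_{L^2},\qquad \sup r|f|\lesssim\|f\|_{H^1}.
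\end{equation}
For $u_0\in H^2$ the solution lies in $C([0,T_+);H^2)$ and depends continuously on $u_0$. If $T_+<\infty$, then $\|u(t)\|_{L^\infty}$ is unbounded \cite{Caz}.

\subsection{Linear estimates}
Let $D(\tau)$ be the Dirichlet Schr\"odinger group on the half-line, so that $D(\tau)(rf)=re^{i\tau\Delta}f$. Put
\[ \|f\|_\la=\sup_{r>0}\frac{|f|}{r}+\frac1\la\int_0^\infty\frac{|f_r|\,dr}{\jb{r/\la}^{7/2}},\qquad k_\tau(r)=\min(\tau^{-1/2},r^2\tau^{-3/2}). \]

\begin{lemma}\label{L:disp}
Let $\tau>0$ and let $S(r)$ tend to $0$ at infinity. Then
\begin{align}
\|D(\tau)S\|_\la&\lesssim\tau^{-1/2}\|S_r\|_{L^1_r},\label{Da}\\
\|D(\tau)S\|_\la&\lesssim(1+\la^2/\tau)\,\tau^{-3/2}\|rS\|_{L^1_r},\label{Db}\\
\|D(\tau)S\|_\la&\lesssim(1+\la^2/\tau)\int_0^\infty k_\tau\,(|S|/r+|S_r|)\,dr.\label{Dc}
\end{align}
The factor $1+\la^2/\tau$ is not needed for the supremum part of the norm. Also, for radial $f$,
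\begin{equation}\label{Agmon}
\|D(\tau)(rf)\|_\la\lesssim\|f\|_{\dot H^1}^{1/2}\|f\|_{\dot H^2}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $f(0)=0$ then $\|f\|_\la\lesssim\|f_r\|_{L^\infty}$. Hence \eqref{Da} follows from the one-dimensional dispersive estimate for the derivative of the odd extension of $S$. In the same way \eqref{Agmon} follows from Agmon's inequality.

The kernel of $D(\tau)$ is a constant times $\tau^{-1/2}e^{i(r^2+r'^2)/4\tau}\sin(rr'/2\tau)$. It is $O(rr'\tau^{-3/2})$, and its $r$-derivative is $O((1+r^2/\tau)r'\tau^{-3/2})$. This gives \eqref{Db}. For \eqref{Dc}, apply \eqref{Db} to $\chi(r/\sqrt\tau)S$ and \eqref{Da} to the rest.
\end{proof}

For $\mu(r)=\min(z,\eps r^{-1/2})$, direct integration gives
\begin{equation}\label{mu}
\begin{gathered}
\|\mu^2\|_{L^2_r}\lesssim\eps z,\qquad \|\mu^4\|_{L^2_r}\lesssim\eps z^3,\\
\int_0^\infty\|k_\tau\mu^4\|_{L^2_r}d\tau\lesssim\int_0^\infty\min(\eps z^3\tau^{-1/2},\eps^4\tau^{-5/4})\,d\tau\lesssim\eps^3z.
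\end{gathered}
\end{equation}

We also need boundary kernels. They vanish for $\tau\le0$, and for $\tau>0$ they are
\[ \Gamma_r(\tau)=\frac{e^{i\pi/4}}{\sqrt{\pi\tau}}e^{ir^2/4\tau},\qquad P_r(\tau)=-\partial_r\Gamma_r=\frac{4\pi ir\,e^{ir^2/4\tau}}{(4\pi i\tau)^{3/2}},\]
\[ \KK_r=\int_0^\infty e^{-\alpha y}P_{r+y}\,dy=\Gamma_r-\alpha\int_0^\infty e^{-\alpha y}\Gamma_{r+y}\,dy. \]
Let $\Omega(p)=e^{-i\pi/4}\sqrt p$. The Laplace transforms of $\Gamma_r$ and $\KK_r$ are $e^{-r\Omega}/\Omega$ and $e^{-r\Omega}/(\Omega+\alpha)$. We have
\begin{equation}\label{ker}
\begin{gathered}
|\KK_r|\lesssim\min(\tau^{-1/2},(1+r)\tau^{-3/2}),\\
|\Gamma_r-\Gamma_0|\lesssim k_\tau(r),\qquad |\partial_\tau(\Gamma_r-\Gamma_0)|\lesssim r^2\tau^{-5/2}.
\end{gathered}
\end{equation}
Convolutions are always taken in time.

\subsection{The linearized equation}
Put
\[ \phi(y)=\frac y{\jb y},\qquad \kappa=1-\phi,\qquad \phi_1=\phi-2y\phi',\qquad U=\frac3{\jb y^4}, \]
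\[ L_+=-\partial_y^2-5U,\qquad L_-=-\partial_y^2-U,\qquad \VV\xi=U(3\xi+2\bar\xi). \]
Then $rQ_q=q\phi(r/\la)$, $L_-\phi=0$ and $L_+\phi_1=0$. Fix a nonzero $\varphi\ge0$ in $C_c^\infty(0,\frac12)$. Note that $\int\phi\varphi>0>\int\phi_1\varphi$.

\begin{lemma}\label{L:emb}
Let $\nu>0$. With Dirichlet conditions at $y=0$, let $f,h$ be bounded solutions of
\[ f=(-\partial_y^2-\nu-i0)^{-1}U(3f+2h),\qquad h=(-\partial_y^2+\nu)^{-1}U(3h+2f). \]
Then $f=h=0$.
\end{lemma}

\begin{proof}
At infinity $h,h'\to0$, and $f=C_0e^{i\sqrt\nu y}+o(1)$ together with its derivative. The quantity $\operatorname{Im}(\bar ff'+\bar hh')$ is constant and vanishes at $0$. Hence $C_0=0$, and $f$ solves a Volterra equation from infinity. Each iteration of the two integral equations now gains a factor $\jb y^{-3}$, so $f,h$ decay rapidly.

The functions $a=f+h$ and $b=f-h$ satisfy $L_+a=\nu b$ and $L_-b=\nu a$. We may assume that they are real. With $X=\jb y^{-2}$ and the $L^2(0,\infty)$ pairing, define
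\[ \mathcal I(a,b)=(L_+a,yb')-(L_-b,ya')+\big(Ua,(4X+2)b-4yb'\big). \]
We use $(yU)'=(4X-3)U$, $y\phi'=X\phi$ and, for $L=-\partial_y^2-kU$,
\[ L(yf')=y(Lf)'+2Lf+k(4X-2)Uf. \]
Put $c=L_+a$. Since $(c,yc')=-\frac12\|c\|^2$,
\[ \mathcal I(a,c)=-2\|c\|^2+\big(c,[-5(4X-2)+(4X+2)+4(4X-3)]Ua\big)=-2\|c\|^2. \]
Put $d=L_-b$ and $j=\phi b'-\phi'b$. Then $d=-j'/\phi$ and $Xb-yb'=-yj/\phi$. Therefore
\[ \mathcal I(d,b)=2\|d\|^2+8\big(d,U(Xb-yb')\big)=2\|d\|^2-4\int_0^\infty\Big(\frac{3}{y\jb y^2}\Big)'j^2dy\ge2\|d\|^2. \]
But $\mathcal I(a,c)=\nu\mathcal I(a,b)=\mathcal I(d,b)$. So $c=d=0$, and $a=b=0$.
\end{proof}

\begin{lemma}\label{L:Liou}
Let $c\ge0$ and $b_0\in\C$. Let $\eta$ be Lipschitz on $\R$, and let $\sigma$ be bounded and continuous. Let $\xi(t,y)$ satisfy $|\xi|\le Cy$ and $\int\xi\varphi\,dy=0$ for all $t$. Put
\[ \ell=\eta\kappa+2(\operatorname{Re}\eta)y\phi',\qquad S=i\ell_t-\VV\xi+\sqrt3\,c\,y\jb y^{-3}. \]
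Suppose that, for all $t,t'\in\R$,
\begin{align}
\eta(t)-\eta(t')&=\int_\R\big(\Gamma_0(t-s)-\Gamma_0(t'-s)\big)\sigma(s)\,ds,\label{Li1}\\
\xi&=b_0y+(\Gamma_y-\Gamma_0)*\sigma-i\int_0^\infty D(\tau)S(t-\tau)\,d\tau.\label{Li2}
\end{align}
Then $\xi$ and $\sigma$ do not depend on $t$, $\sigma+\alpha c=b_0$, and $|\xi|\le C_*cy$ with $C_*$ absolute.
\end{lemma}

\begin{proof}
The last integral converges absolutely because $S=O(\jb y^{-2})$.

\emph{Nonzero frequencies.} Convolve all functions in time with a real Schwartz function whose Fourier transform has compact support in $\R\setminus\{0\}$. We keep the same letters. The constants $b_0,c$ disappear, and $\eta$ becomes bounded. By \eqref{Li1}, $\sigma$ is obtained from $\eta$ by the multiplier $\Omega$. We claim that
\begin{equation}\label{ellid}
\ell=\eta+(\Gamma_y-\Gamma_0)*\sigma-i\int_0^\infty D(\tau)(i\ell_t+\ell_{yy})(t-\tau)\,d\tau.
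\end{equation}
Both sides are sums of convolutions of $\eta$ and $\bar\eta$ with integrable kernels, so it suffices to consider exponentials. For $\eta=e^{pt}$ with $\operatorname{Re}p>0$, both sides are the $L^2$ solution of the same boundary value problem. Letting $\operatorname{Re}p\downarrow0$ proves \eqref{ellid}.

Now $\eta-\ell=(\operatorname{Re}\eta)\phi_1+i(\operatorname{Im}\eta)\phi$, so $\ell_{yy}=\VV(\eta-\ell)$. Subtracting \eqref{ellid} from \eqref{Li2}, we find that $\zeta=\xi+\eta-\ell$ solves
\[ \zeta=i\int_0^\infty D(\tau)\VV\zeta(t-\tau)\,d\tau. \]
Thus $Y=\jb y^{-2}(\zeta,\bar\zeta)\in L^\infty_tL^2_y$ solves a linear equation $Y=\mathcal T*Y$. The Hilbert--Schmidt norm of $\mathcal T(\tau)$ is $O(\min(\tau^{-1/2},\tau^{-3/2}))$. By Lemma \ref{L:emb} and the Fredholm alternative, $1-\widehat{\mathcal T}(\nu)$ is invertible for every real $\nu\ne0$.

We apply Wiener's argument. Fix $\nu\ne0$. After a smooth frequency cutoff to a small neighborhood of $\nu$, the kernel $\mathcal T-\widehat{\mathcal T}(\nu)\delta_0$ has arbitrarily small $L^1$ norm. A Neumann series then shows that $\widehat Y$ vanishes near $\nu$. Hence $\zeta=0$. Pairing with $\varphi$ gives $\eta=0$, and so $\xi=\sigma=0$.

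\emph{Zero frequency.} We return to the original functions. We have shown that $\xi$, $\sigma$ and $\eta'$ have temporal spectrum in $\{0\}$. Being bounded, they are constant in $t$. By \eqref{Li1}, $|\eta(t)-\eta(0)|\lesssim|t|^{1/2}$, so $\eta'=0$. Since $\int(\Gamma_y-\Gamma_0)d\tau=-y$, \eqref{Li2} becomes
\[ \xi''+\VV\xi=\sqrt3\,c\,y\jb y^{-3},\qquad \xi(0)=0,\qquad \xi'(\infty)=b_0-\sigma. \]
Pair the imaginary part with $\phi$ and the real part with $\phi_1$. Both functions tend to $1$ at infinity, and we obtain
\[ \xi'(\infty)=\sqrt3\,c\int_0^\infty\frac{y^2(y^2-1)}{\jb y^6}\,dy=\alpha c. \]
Finally, the equation and the orthogonality condition determine $\xi$ as $c$ times a fixed function of size $O(y)$.
\end{proof}

\section{Decomposition near the ground state}

Let $u$ be a radial $H^2$ solution on $I=[t_0,T_+)$ with $\|u\|_{H^1}\le E_0$. Suppose that \eqref{tube} holds on $I$. Implicit constants may depend on $E_0$, and $\eps_0$ is small.

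\subsection{Modulation}
Given $q$, put $\kappa_\la(r)=\kappa(r/\la)$ and
\[ \widetilde Q=\frac qr(1-\chi\kappa_\la),\qquad g=u-\widetilde Q,\qquad \xi=rg,\qquad \overline Q=\frac{|q|}{\la+r}. \]
Then $\widetilde Q=Q_q$ for $r\le1$. For $\la\le1$ we have $|\widetilde Q-Q_q|\lesssim|q|\la^2r^{-3}$ and $|\widetilde Q|+r|\widetilde Q_r|\lesssim\overline Q$.

\begin{lemma}\label{L:mod}
There is $q\in C^1(I)$ such that, with $\eps=C\sqrt{\eps_0}$,
\begin{equation}\label{mod}
\int_0^\infty\xi\,\varphi(r/\la)\,dr=0,\qquad r^{1/2}|g|\le\eps,\qquad |q|\le\eps.
\end{equation}
Whenever \eqref{mod} holds with a small $\eps$,
\begin{equation}\label{qdot}
\la|\dot q|\lesssim\la^{-2}\int_0^\la|\xi|\,dr+|q|,\qquad |\dot q|\lesssim\eps\la^{-3/2},\qquad \Big|\frac{d\la^2}{dt}\Big|\lesssim\eps.
\end{equation}
\end{lemma}

\begin{proof}
Let $q$ realize \eqref{tube} up to a factor $2$. Then $|ru|\ge|q|/2$ for $\la\le r\le c\la/\eps_0^2$. The mass bound gives $\la\lesssim\eps_0$. Two such values of $q$ have ratio $1+O(\eps_0)$.

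For $q>0$, a variation $\delta q$ changes $q\phi(r/\la)$ by $(\operatorname{Re}\delta q)\phi_1+i(\operatorname{Im}\delta q)\phi$. The implicit function theorem therefore gives a unique nearby $q$ with the orthogonality condition. This $q$ is $C^1$ in $t$.

For $r\le1$ we have
\[ i\xi_t+\xi_{rr}=-i\partial_t\big(q\phi(r/\la)\big)+r\big(F(u)+|Q_q|^4Q_q\big). \]
On the support of $\varphi(\cdot/\la)$, the last term is $O(\la^{-2}|\xi|+\la^{-1/2})$. Differentiate the orthogonality condition and integrate by parts. The term in which the time derivative falls on $\varphi(r/\la)$ is $O(\eps\la|\dot q|)$ and is absorbed. This proves the first estimate in \eqref{qdot}, and the other two follow from it.
\end{proof}

\begin{lemma}\label{L:sup}
The function $n(t)=\la(t)^{1/2}\|u(t)\|_{L^\infty}$ satisfies
\[ n(t)\le\la(t)^{1/2}\|e^{i(t-t_0)\Delta}u(t_0)\|_{L^\infty}+C+\tfrac12\sup_{I\cap[t-\la(t)^2,\,t]}n. \]
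\end{lemma}

\begin{proof}
By \eqref{Dc} and \eqref{rad},
\[ \|e^{i\tau\Delta}F(u)\|_{L^\infty}\lesssim\|k_\tau(|u|^4+|u|^2)\|_{L^2_r}. \]
Since $|u|\lesssim\min(r^{-1/2},r^{-1})$, the cubic part is $O(\min(\tau^{-3/4},\tau^{-5/4}))$ and the quintic part is $O(\tau^{-5/4})$. In the Duhamel formula, the cubic part and the lags $\tau\ge\la(t)^2$ thus contribute $O(\la(t)^{-1/2})$.

For $\tau\le\la(t)^2$ the scale is comparable to $\la(t)$, by \eqref{qdot}. There $|u|\lesssim\overline Q+\min(z,\eps r^{-1/2})$, where $z$ is the supremum of $\|u\|_{L^\infty}$ on this time interval. Now use $\|\overline Q^4\|_{L^2_r}\lesssim\la^{-3/2}$ and \eqref{mu}.
\end{proof}

We say that $(\mathrm H_\eps)$ holds on an interval if, on that interval, \eqref{mod} holds and
\[ \|u\|_{H^1}+\la^{1/2}\|u\|_{L^\infty}\le E_1. \]
From now on implicit constants may depend on $E_1$. Suppose that $T_+<\infty$ and that $(\mathrm H_\eps)$ holds on $I$. Then $\la\to0$ at $T_+$, and \eqref{qdot} gives
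\begin{equation}\label{life}
T_+-t\gtrsim\la(t)^2/\eps.
\end{equation}

\subsection{The equation on the half-line}
The function $v=q+\xi=ru+q\chi\kappa_\la$ satisfies $v(t,0)=q(t)$ and $iv_t+v_{rr}=S$, where $S=S_1+S_2$,
\[ S_1=rF(\widetilde Q)+(i\partial_t+\partial_r^2)(q\chi\kappa_\la),\qquad S_2=r\big(F(u)-F(\widetilde Q)\big). \]
For $r\le1$ we have $S_1=i\partial_t(q\kappa_\la)+r|Q_q|^2Q_q$.

For $t<t_0$ we set $S=0$ and $q(t)=q(t_0)e^{t-t_0}$. Define
\begin{equation}\label{sigma}
\sigma=-i\Gamma_0*\dot q=\frac{e^{-i\pi/4}}{2\sqrt\pi}\int_0^\infty\frac{q(t)-q(t-\tau)}{\tau^{3/2}}\,d\tau,\qquad \rho=\sigma+\alpha q.
\end{equation}
Let $V$ be the free solution on the half-line with boundary value $q$ which vanishes as $t\to-\infty$. By the Laplace transform,
\begin{equation}\label{V}
\begin{gathered}
q=\Gamma_0*\sigma=\KK_0*\rho,\qquad V=\Gamma_r*\sigma=\KK_r*\rho,\\
V_r=i\Gamma_r*\dot q,\qquad V(t_0,r)=q(t_0)e^{-r\Omega(1)}.
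\end{gathered}
\end{equation}
The difference $v-V$ vanishes at $r=0$. The Duhamel formula therefore gives
\begin{equation}\label{rep}
\xi(t)=b(t)+V(t)-q(t)-i\int_0^1D(\tau)S(t-\tau)\,d\tau,
\end{equation}
where
\begin{gather*}
b(t)=ra(t)-i\int_1^\infty D(\tau)S(t-\tau)\,d\tau,\qquad a(t)=e^{i(t-t_0)\Delta}h_0,\\
h_0=u(t_0)+\frac{q(t_0)}r\big(\chi\kappa_{\la(t_0)}-e^{-r\Omega(1)}\big)\in H^2.
\end{gather*}
We measure the remainder by
\[ z(t)=\|\xi(t)\|_{\la(t)}+|q(t)|\quad(t\ge t_0),\qquad z(t)=|q(t)|\quad(t<t_0). \]
Under $(\mathrm H_\eps)$ we have $\|g\|_{L^\infty}\le z\lesssim\la^{-1/2}$, $\la|\dot q|\lesssim z$, and $\|g\|_{L^2_r}+\|\xi_r\|_{L^2_r}\lesssim1$.

\begin{lemma}\label{L:S}
Assume $(\mathrm H_\eps)$ at time $s$. Let $\la,z,S$ be evaluated at $s$, and put $\mu=\min(z,\eps r^{-1/2})$. For $R\ge1$,
\begin{equation}\label{S1}
\|S_r\|_{L^1_r}\lesssim\frac z\la,\qquad \int_{R\la}^\infty\Big(\frac{|S|}r+|S_r|\Big)dr\lesssim(R^{-1/2}+\eps)\frac z\la.
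\end{equation}
If $\la^2+\la'^2\lesssim\tau$, then
\begin{equation}\label{S2}
\|D(\tau)S\|_{\la'}\lesssim z\la^{3/4}\tau^{-11/8}+\|k_\tau(\mu^4+\mu^2)\|_{L^2_r}.
\end{equation}
If $\la'\le1\le\tau$, then
\begin{equation}\label{S3}
\|D(\tau)S\|_{\la'}\lesssim z\min\big\{\eps,\ (\eps+\|u\|_{L^2}^2)\tau^{-3/2}\big\}.
\end{equation}
\end{lemma}

\begin{proof}
We have the pointwise bounds
\begin{gather*}
|S_1|+(\la+r)|\partial_rS_1|\lesssim z\la(\la+r)^{-2},\\
|S_2|/r\lesssim w|g|,\qquad |\partial_rS_2|\lesssim w(|g|+|\xi_r|),\qquad w:=\overline Q^4+\overline Q^2+\mu^4+\mu^2.
\end{gather*}

\emph{Proof of \eqref{S1}.} The terms coming from $S_1$ and $\overline Q^4$ are bounded by the definition of $z$. For the others use the Cauchy--Schwarz inequality, \eqref{mu}, the bound $z^2\lesssim1/\la$, and
\[ \|\overline Q^2\|_{L^2_r(r>R\la)}\lesssim\jb R^{-3/2}\la^{-1/2}\lesssim\jb R^{-3/2}|q|/\la\qquad(R\ge0). \]

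\emph{Proof of \eqref{S2}.} By \eqref{Dc}, $S_1$ contributes
\[ O\big(z\la\tau^{-3/2}\log(2+\tau/\la^2)\big)=O(z\la^{3/4}\tau^{-11/8}). \]
Split $S_2$ by $\chi(r/R_0)$, where $R_0=\max(|q|/z,|q|^2/\eps^2)\le1$. For $r\le2R_0$ we have $\mu\lesssim\overline Q$. The inner part therefore has $\|r\,\cdot\,\|_{L^1_r}\lesssim\la z$, and we apply \eqref{Db}. For $r\ge R_0$ we have $\overline Q\lesssim\mu$. There we apply \eqref{Dc} and the Cauchy--Schwarz inequality.

\emph{Proof of \eqref{S3}.} The pointwise bounds give $\|r\chi(r/2)S\|_{L^1_r}\lesssim\eps z$. For $r\ge2$ we have $S=rF(u)$ and $|u|\lesssim\mu\lesssim1$. So the outer part has $\|\partial_r\,\cdot\,\|_{L^1_r}\lesssim\eps z$ and $\|r\,\cdot\,\|_{L^1_r}\lesssim z\|u\|_{L^2}^2$. Now apply \eqref{Da} and \eqref{Db}.
\end{proof}

For a parameter $T\ge1$ we use the weight
\[ \omega(t)=(T+t-t_0)^{-3/2}\quad(t\ge t_0),\qquad \omega(t)=T^{-3/2}e^{t-t_0}\quad(t<t_0). \]
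Uniformly in $T$,
\begin{equation}\label{conv}
\int_0^\infty\min(\tau^{-1/2},\tau^{-3/2})\,\omega(t-\tau)\,d\tau\lesssim\omega(t).
\end{equation}
Suppose that $(\mathrm H_\eps)$ holds and $z\le Z\omega$ on $[t_0,t]$, and that $\|u\|_{L^2}^2\le\eps T^{1/2}$. Integrate \eqref{S3}, splitting at $\tau=\frac12(T+t-t_0)$ and using $\int_{t_0}^\infty\omega=2T^{-1/2}$. This gives
\begin{equation}\label{far}
\|b(t)-ra(t)\|_{\la(t)}\lesssim\eps^{1/3}Z\omega(t).
\end{equation}

\section{The boundary law}

The next proposition says that $\rho=\sigma+\alpha q$ is asymptotically equal to $b_r(t,0)$. Since $\sigma=-V_r(t,0)$, this is the boundary condition of \eqref{Robin} for the outer solution $V+b$. Put
\[ \ZZ=z+K|\rho|, \]
where $K\ge1$ is a constant depending only on $E_1$. It is fixed at the end of the following proof. Until then, implicit constants do not depend on $K$.

\begin{proposition}\label{P:core}
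Consider a sequence of solutions as above, with a common $E_1$. Their $t_0,T_+,T$ may vary, and we omit the index $n$ from them. Let $t_n$ be times, let $\la_n=\la(t_n)$, and let $Z_n>0$, $L_n\to\infty$, $\eps_n\to0$. Assume the following.
\begin{enumerate}
\item[\rm(i)] We have $t_0\le t_n-L_n\la_n^2$ and $t_n+L_n\la_n^2<T_+$. Moreover $(\mathrm H_{\eps_n})$ holds on $I\cap[t_n-2,t_n+L_n\la_n^2]$.
\item[\rm(ii)] $\ZZ(s)\le Z_n\omega(s)/\omega(t_n)$ for all $s\le t_n+L_n\la_n^2$.
\item[\rm(iii)] $b(t_n+\la_n^2t,\la_ny)/(\la_nZ_n)\to b_0y$ locally uniformly, for some $b_0\in\C$.
\end{enumerate}
Then
\[ \frac{\rho(t_n)}{Z_n}\to b_0,\qquad \limsup_{n\to\infty}\frac{z(t_n)-\|b(t_n)\|_{\la_n}}{Z_n}\le\frac14. \]
\end{proposition}

\begin{proof}
We may pass to subsequences, assume $\eps_nL_n\to0$, and multiply by a phase so that $q(t_n)>0$. By \eqref{qdot}, $q(t)/q(t_n)\to1$ and $\omega(t)/\omega(t_n)\to1$ uniformly for $|t-t_n|\le L_n\la_n^2$. By (ii), \eqref{V}, \eqref{ker} and \eqref{conv}, for $t\le t_n+L_n\la_n^2$ and $0<h\le1$,
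\begin{equation}\label{qb}
|q(t)|+|\sigma(t)|+\frac{|q(t)-q(t-h)|}{\sqrt h}\lesssim\frac{Z_n}{K}\,\frac{\omega(t)}{\omega(t_n)}.
\end{equation}

\emph{Step 1. Intermediate lags.} Let $|t-t_n|\le L_n\la_n^2$, $\la=\la(t)$ and $L\ge1$. We claim that
\begin{equation}\label{mem}
\int_{L\la^2}^1\|D(\tau)S(t-\tau)\|_{\la}\,d\tau\lesssim(L^{-3/8}+\eps_n^{3/40})Z_n.
\end{equation}
Write $\la'=\la(t-\tau)$. By \eqref{qdot} and \eqref{qb},
\[ \la'^2\le\la^2+C\eps_n\tau,\qquad \sqrt{\la'}\le\sqrt\la+CZ_n\sqrt\tau. \]
So \eqref{S2} applies. By \eqref{mu}, its second term has integral $O(\eps_nZ_n)$.

Consider its first term. Where $\la'\le4\la$, it is $O(Z_n\la^{3/4}\tau^{-11/8})$, with integral $O(L^{-3/8}Z_n)$. Elsewhere $\la'\lesssim\min(Z_n^2\tau,\sqrt{\eps_n\tau})$. Using also $z\lesssim\la'^{-1/2}$, we bound the term there by
\[ C\min\big(Z_n^{5/2}\tau^{-5/8},\ \eps_n^{1/8}\tau^{-5/4}\big). \]
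The integral of this function is $O(\eps_n^{3/40}Z_n)$, which proves \eqref{mem}.

\emph{Step 2. The limit.} In the variables $(t,y)$ of (iii), put
\[ \xi_n=\frac{\xi}{\la_nZ_n},\qquad \eta_n=\frac{q-q(t_n)}{\la_nZ_n},\qquad \sigma_n=\frac\sigma{Z_n},\qquad S_n=\frac{\la_nS}{Z_n}. \]
We may assume that $q(t_n)/Z_n\to c$, and $c\lesssim1/K$ by \eqref{qb}.

On bounded time intervals the $\eta_n$ are uniformly Lipschitz and $|\xi_n|\lesssim y$. Also $\partial_y\xi_n$ is bounded in $L^1_{\rm loc}$, and $\partial_t\xi_n$ is bounded in the sense of distributions. Hence, along a subsequence, $\eta_n\to\eta$ locally uniformly and $\xi_n\to\xi_\infty$ in $C_{\rm loc}(\R;L^1_{\rm loc})$.

Next take an increment of length $h\le\la_n^2$ in the integral formula \eqref{sigma}. For $\tau\le\la_n^2$ the numerator changes by $O(\min(\tau,h)Z_n/\la_n)$. For larger $\tau$ we use \eqref{qb} and \eqref{conv}. This shows that the $\sigma_n$ are uniformly H\"older continuous of order $\frac12$. So $\sigma_n\to\sigma_\infty$ locally uniformly, along a subsequence.

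On bounded sets, the part of $S_n$ which is at least quadratic in $g$ tends to zero uniformly. This follows from $|g|\lesssim\min(Z_n,\la^{-1/2},\eps_nr^{-1/2})$. The terms linear in $g$ which come from $|u|^2u$ are $O(\la_n)$. Consequently $S_n$ converges weakly, on bounded sets, to the source of Lemma \ref{L:Liou} built from $\eta,\xi_\infty,c$.

We pass to the limit in \eqref{rep} and in the increments of $q=\Gamma_0*\sigma$. In the integrals against $\sigma$, the rescaled lags larger than $L$ contribute $O(L^{-1/2}+\la_n)$, by \eqref{qb} and \eqref{conv}. In the Duhamel term they are controlled by \eqref{mem}. For lags up to $L$, the region $y\ge R$ contributes $O(\sqrt L(R^{-1/2}+\eps_n))$, by \eqref{Da} and \eqref{S1}. Let $n$, $R$ and $L$ tend to infinity in this order. We obtain \eqref{Li1} and \eqref{Li2}.

Lemma \ref{L:Liou} now gives $\sigma_\infty+\alpha c=b_0$, which is the first assertion. It also gives $|\xi_\infty|\le C_*cy$.

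\emph{Step 3. The size of $z(t_n)$.} Let $\theta\in(0,1)$. We estimate \eqref{rep} at $t_n$ in the norm $\|\cdot\|_{\la_n}$, starting with the Duhamel term.

By \eqref{Da} and \eqref{S1}, the rescaled lags below $\theta$ contribute $O(\sqrt\theta Z_n)$. Those above $L$ are handled by \eqref{mem}. For lags in $[\theta,L]$, split the source by $\chi(y/R)$. The outer part contributes $O(\sqrt L(R^{-1/2}+\eps_n)Z_n)$. By \eqref{qdot} and Step 2,
\[ \limsup_n\ \sup_{-L\le t\le0}\int_0^{2R}y|S_n|\,dy\le C_R\,c. \]
So, by \eqref{Db}, the inner part contributes at most $(C_{\theta,R}/K+o(1))Z_n$.

It remains to estimate $V-q$. For $r\le1$ use $V-q=(\Gamma_r-\Gamma_0)*\sigma$, and for $r\ge1$ use $V=\KK_r*\rho$. Then \eqref{ker} and \eqref{qb} give $|V-q|/r\lesssim Z_n/K$. For the derivative write
\[ V_r=-\sigma+i(\Gamma_r-\Gamma_0)*\dot q. \]
The lags below $\theta\la_n^2$ contribute $O(\sqrt\theta Z_n)$. For the other lags, integrate by parts against $q(t_n-\tau)-q(t_n)$, and use \eqref{ker} and \eqref{qb}. We get
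\[ |V_r|\lesssim\sqrt\theta Z_n+(1+y^2/\theta)Z_n/K. \]
Altogether,
\[ \limsup_n\frac{z(t_n)-\|b(t_n)\|_{\la_n}}{Z_n}\le C\Big(\sqrt\theta+L^{-3/8}+\sqrt{L/R}\Big)+\frac{C_{\theta,R}}K. \]
Choose $\theta$, $L$, $R$ and finally $K$ so that the right side is at most $\frac14$.
\end{proof}

\begin{proposition}\label{P:decay}
There are $\eps_1>0$ and $C_1$, depending only on $E_1$, with the following property. Suppose that $(\mathrm H_\eps)$ holds on $I$ with $\eps\le\eps_1$, and that $\|u\|_{L^2}^2\le\eps T^{1/2}$. Suppose also that
\[ |q(t_0)|\le A\omega(t_0),\qquad \|ra(t)\|_{\la(t)}\le A\omega(t)\quad(t\in I). \]
Then $\ZZ\le C_1A\omega$ on $(-\infty,T_+)$.
\end{proposition}

\begin{proof}
The bound is clear for $t<t_0$. On $I$ the function $\ZZ$ is continuous, and
\begin{equation}\label{crude}
\ZZ\lesssim\la^{-1/2}.
\end{equation}
For $z$ we already know this. For $\sigma$, use \eqref{sigma} with $|\dot q|\lesssim\la^{-3/2}$ for $\tau\le\la^2$, and $|q(t-\tau)|\lesssim\tau^{1/4}$ for $\tau\ge\la^2$.

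Suppose the proposition fails. Then there are solutions with $\eps_n\to0$ for which $\ZZ/(A\omega)$ exceeds $n$ somewhere. Choose $L_n\to\infty$ with $L_n\eps_n\to0$. By \eqref{life}, $t+L_n\la(t)^2<T_+$ for all $t\in I$.

Start from the first time $t$ at which $\ZZ/(A\omega)=n$. If this ratio doubles before $t+L_n\la(t)^2$, move to the first time at which it does, and repeat. Each move multiplies $\la^{1/2}\ZZ$ by at least $\frac32$. By \eqref{crude} the process stops, say at $t_n$. Then (ii) of Proposition \ref{P:core} holds with $Z_n=2\ZZ(t_n)\ge2nA\omega(t_n)$.

We claim that $(t_n-t_0)/\la_n^2\to\infty$. Otherwise, along a subsequence, \eqref{rep}, \eqref{V}, \eqref{Da} and \eqref{S1} give
\[ \ZZ(t)\lesssim A\omega(t_0)+\frac1{\la_n}\int_{t_0}^t\frac{\ZZ(s)}{\sqrt{t-s}}\,ds\qquad(t_0\le t\le t_n) \]
on an interval of length $O(\la_n^2)$. Gronwall's lemma would then bound $\ZZ(t_n)/(A\omega(t_n))$, which is impossible.

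So (i) holds, after decreasing $L_n$. By \eqref{far}, $\|b\|_\la=o(Z_n)$ on the rescaled time windows. Hence (iii) holds with $b_0=0$. Proposition \ref{P:core} gives $\ZZ(t_n)\le(\frac14+o(1))Z_n$. This contradicts $Z_n=2\ZZ(t_n)$.
\end{proof}

\section{Part I: The concentration rate}

We prove Theorem \ref{T1}. Let $q$ be given by Lemma \ref{L:mod}.

The free term in Lemma \ref{L:sup} is bounded, because $u(t_0)\in H^2$. Hence $n(t)$ is bounded. The free term also tends to zero at $T_+$. If $T_+=\infty$, this follows from dispersion. If $T_+<\infty$, then $\la$ has a limit by \eqref{qdot}, and the limit is zero since $\|u\|_{L^\infty}$ is unbounded. It follows that $\limsup_{t\to T_+}n(t)\le2C$.

After increasing $t_0$, we therefore have $(\mathrm H_\eps)$ on $I$, with $E_1$ depending only on $E_0$. We take $\eps_0$ so small that $\eps\le\eps_1$, and $T$ so large that $E_0^2\le\eps T^{1/2}$.

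\emph{Finite time.} Here $\omega$ is bounded below on $I$. By \eqref{Agmon}, the hypothesis of Proposition \ref{P:decay} holds for some $A$. So $z$ and $\sigma$ are bounded. Then $q=\Gamma_0*\sigma$ is H\"older continuous of order $\frac12$, and it vanishes at $T_+$. This proves (b).

\emph{Infinite time.} We have
\[ e^{i(t-t_0)\Delta}u(t_0)=e^{it\Delta}u_0-i\int_0^{t_0}e^{i(t-s)\Delta}F(u)\,ds. \]
Here $u_0\in L^1$ and $F(u)\in L^\infty([0,t_0];L^1)$. Also $h_0-u(t_0)\in L^1$. By \eqref{Db} and \eqref{Agmon}, the hypothesis of Proposition \ref{P:decay} holds for some $A$. Thus
\begin{equation}\label{dec}
\ZZ(t)\lesssim_ut^{-3/2}.
\end{equation}
This gives the stated bound on $u-Q_q$. It also gives $\|F(u)\|_{L^1}+\|rS\|_{L^1_r}\lesssim z$, which is integrable in time.

Consequently the Fourier transform of $e^{-it\Delta}u(t)$ converges uniformly. The limit $\widehat{u_+}$ is continuous, and
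\[ \widehat{u_+}(0)=\int u_0\,dx-i\int_0^\infty\!\!\int F(u)\,dx\,dt. \]
The $H^1$ bound then yields convergence in $H^s$ for $0\le s<1$.

Since $|g|\lesssim\min(z,1/r)$, \eqref{dec} shows that $(\mathrm H_{\eps(t)})$ holds on $[t/2,\infty)$ with $\eps(t)\to0$. By \eqref{S3}, the times $s\in[t/2,t-1]$ contribute $o(t^{-3/2})$ to $b(t)/r$. To the remaining part we apply dominated convergence, using the explicit kernel of $D$. Uniformly for $r\le1$,
\begin{gather*}
(4\pi it)^{3/2}\,b(t,r)/r\to\mathfrak m,\\
\mathfrak m=\int u_0\,dx-i\int_0^{t_0}\!\!\int F(u)\,dx\,dt+\int(h_0-u(t_0))\,dx-4\pi i\int_{t_0}^\infty\!\!\int_0^\infty rS\,dr\,dt.
\end{gather*}
Recall that $S=rF(u)+(i\partial_t+\partial_r^2)(q\chi\kappa_\la)$. We have $\int r\partial_r^2(q\chi\kappa_\la)\,dr=q$ and $\int re^{-r\Omega(1)}dr=i$. The term with $\partial_t$ cancels the term $\chi\kappa_{\la(t_0)}$ in $h_0$. Therefore
\begin{equation}\label{m}
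\mathfrak m=\widehat{u_+}(0)-4\pi i\int_\R q\,dt.
\end{equation}

Apply Proposition \ref{P:core} to any sequence $t_n\to\infty$, with $Z_n$ a fixed large multiple of $t_n^{-3/2}$. It gives $(4\pi it)^{3/2}\rho(t)\to\mathfrak m$. Now $q=\KK_0*\rho$, where
\[ \int\KK_0\,d\tau=\frac1\alpha,\qquad (4\pi i\tau)^{3/2}\KK_0(\tau)\to\frac{4\pi i}{\alpha^2}. \]
In particular $\int\rho=\alpha\int q$. Splitting the convolution at $t/2$, we obtain
\[ (4\pi it)^{3/2}q(t)\to\frac{\mathfrak m}\alpha+\frac{4\pi i}{\alpha}\int_\R q\,dt. \]
Together with \eqref{m}, this is \eqref{law}. The last two limits in (a) follow from $\la=|q|^2/\sqrt3$ and $\|Q_q\|_{L^\infty}=\sqrt3/|q|$. \qed

\section{Part II: Global and blow-up solutions with one bubble}

We prove Theorem \ref{T2}. Constants may depend on $h$. They are uniform when $h$ lies in a compact subset of a finite-dimensional space.

\subsection{Choice of $\beta$}
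We recall the following facts from \cite[Section 5]{DM}. The linearization of the quintic equation at a ground state has eigenvalues $\pm e_0\ne0$, with Schwartz eigenfunctions. Pairing with these gives real-linear functionals $\fa_\pm$, represented by Schwartz functions. They vanish on the kernel and evolve by the factors $e^{\pm e_0t}$ under the linear flow. The Hessian of the quintic energy is coercive in $\dot H^1_{\rm rad}$ on the common kernel of $\fa_\pm$, modulo the phase and scaling directions.

The eigenfunctions solve a linear ODE system, so they do not vanish identically for $|x|>1$. We may thus fix $H\in\mathcal H$, supported in $|x|>1$, with $\fa_+(H)=1$.

Let $u_0$ be given by \eqref{data}, with $|\beta|\le1$ and $\delta$ small. Then $q(0)=\delta$. Put $G=u-Q_q$, and let $\fa_\pm(t)$ be the values of $\fa_\pm$ on $\la^{1/2}(|q|/q)\,G(t,\la\,\cdot)$. Initially
\begin{gather*}
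\|G\|_{\dot H^1}+\|u\|_{L^2}\lesssim\delta,\qquad |E(u)-m|\lesssim\delta^2,\\
\fa_\pm(0)=\beta\la_0^{1/2}\fa_\pm(H)+O(\delta^3).
\end{gather*}
Suppose that $\|G\|_{\dot H^1}$ remains below a small fixed constant. Then $\|u\|_{L^4}^4\gtrsim\la$. Expanding the energy, and using the orthogonality condition in \eqref{mod}, we get
\[ \|G\|_{\dot H^1}^2+\la\lesssim\delta^2+\fa_+^2+\fa_-^2. \]
By \eqref{qdot}, $\la^2|\dot q/q|\lesssim\|G\|_{\dot H^1}+\la$. The equation therefore gives
\[ |\la^2\dot\fa_\pm\mp e_0\fa_\pm|\lesssim\|G\|_{\dot H^1}^2+\la. \]
So, as long as $|\fa_\pm|\le\delta$,
\begin{equation}\label{hyp}
\|G\|_{\dot H^1}+|q|\lesssim\delta,\qquad |\la^2\dot\fa_\pm\mp e_0\fa_\pm|\le C_2\delta^2.
\end{equation}

Let $J=2C_2/e_0$. Choose $\beta_0=O(\delta)$ such that $\pm\fa_+(0)>J\delta^2$ for $\beta=\pm\beta_0$. For $|\beta|\le\beta_0$, \eqref{hyp} keeps $\fa_-=O(\delta^2)$. It also shows that $|\fa_+|$ increases once it reaches $J\delta^2$.

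Let $O_\pm$ be the set of $\beta$ for which $\pm\fa_+>J\delta^2$ at some time up to which $|\fa_+|<\delta$. These sets are open and disjoint, and they contain $\pm\beta_0$ respectively. Hence some $\beta\in(-\beta_0,\beta_0)$ lies in neither. For every such $\beta$, \eqref{hyp} holds on all of $[0,T_+)$.

\subsection{Comparison with the linear flow}
Fix such a $\beta$, and take $t_0=0$ and $T=1$. By \eqref{Agmon}, $\|e^{it\Delta}u_0\|_{L^\infty}\lesssim\delta^{-1}$, while $\la^{1/2}\lesssim\delta$. Lemma \ref{L:sup} then gives $(\mathrm H_\eps)$ on $[0,T_+)$, with $\eps=C\delta$ and $E_1$ independent of $\delta$. In the present case
\[ h_0=\delta h_*+\beta H(\cdot/\la_0),\qquad h_*=h+\frac{\chi-e^{-r\Omega(1)}}r\in H^2\cap L^1. \]
Put $a_*=e^{it\Delta}h_*$. By Lemma \ref{L:disp},
\[ \|ra_*\|_\la\lesssim\jb t^{-3/2},\qquad \|re^{it\Delta}H(\cdot/\la_0)\|_\la\lesssim\min(1,\la_0t^{-1/2})\jb t^{-1}. \]
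Moreover $\jb t^{3/2}a_*$ is uniformly continuous on $[0,\infty)\times\{r\le1\}$. Proposition \ref{P:decay} gives $\ZZ\lesssim\delta\omega$.

Now take any sequences $\delta_n\to0$ and $t_n\in[\delta_n,T_+)$. Apply Proposition \ref{P:core} with $Z_n=C\delta_n\omega(t_n)$, along a subsequence on which $a_*(t_n,0)/\omega(t_n)$ converges. Condition (i) follows from \eqref{life} and $\la_n\lesssim\delta_n^2$. Condition (iii) follows from the last display and \eqref{far}. We conclude that
\[ \rho(t)=\delta a_*(t,0)+o(\delta)\omega(t)\qquad\text{uniformly for }\delta\le t<T_+. \]
Define $\rho_*(t)=a_*(t,0)$ for $t>0$, and $\rho_*(t)=(\alpha+\Omega(1))e^t$ for $t\le0$. Then $\rho=\delta\rho_*$ for $t\le0$, and $\rho-\delta\rho_*=O(\delta)$ on $[0,\delta]$. By \eqref{V} and \eqref{conv},
\[ q=\delta\,\KK_0*\rho_*+o(\delta)\omega. \]
Finally, for $t>0$,
\begin{equation}\label{gam}
\KK_0*\rho_*(t)=\gamma_h(t)=-i\int_0^\infty\KK_r(t)\,(\chi+rh)\,dr.
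\end{equation}
Indeed, all three functions have the Laplace transform $-i(\Omega+\alpha)^{-1}\int e^{-r\Omega}(\chi+rh)\,dr$. This proves \eqref{lin}.

\subsection{Global solutions}
Suppose that $\inf\jb t^{3/2}|\gamma_h|>0$. Then \eqref{lin} gives $|q(t)|\gtrsim\delta\jb t^{-3/2}$ for small $\delta$. By Theorem \ref{T1}, $T_+=\infty$ and $\widehat{u_+}(0)\ne0$.

We check that such $h$ are dense. By \eqref{gam}, the function $\widetilde\gamma_h=\jb t^{3/2}\gamma_h$ is smooth on $(0,\infty)$ and continuous on $[0,\infty]$, with $\widetilde\gamma_h(0)=1$. We have $(\alpha-\partial_r)\KK_r=P_r$. So, for each $t\in(0,\infty]$, the linear functional $h\mapsto\widetilde\gamma_h(t)-\widetilde\gamma_0(t)$ is nonzero.

Given $h$, choose $t_1>0$ such that $\widetilde\gamma_h\ne0$ on $[0,t_1]$. Cover $[t_1,\infty]$ by finitely many compact intervals. We choose them so that on the $j$th interval $\widetilde\gamma_{h_j}-\widetilde\gamma_0$ has no zero, for some $h_j\in\mathcal H$. The complex numbers $c$ for which $\widetilde\gamma_{h+ch_j}$ vanishes on that interval form a null set. Successive arbitrarily small perturbations therefore remove all zeros. This proves (a).

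\subsection{Blow-up in finite time}
The functions $\KK_r(1)$ and $\partial_t\KK_r(1)$ of $r$ are linearly independent, because $P_r(1)$ and $\partial_tP_r(1)$ are. So there are $h_1,h_2\in\mathcal H$ with
\[ \gamma_{h_1}(1)=0,\qquad \gamma_{h_1}'(1)=1,\qquad \gamma_{h_2}(1)-\gamma_0(1)=i. \]
Fix a small $d>0$, and consider $h=h_1+d\zeta h_2$ with $\zeta\in[-1,1]$. For $|t-1|\le d$,
\begin{equation}\label{wind}
\gamma_h(t)=t-1+id\zeta+O(d^2).
\end{equation}

Define $O_\pm$ as before, now in the rectangle $|\zeta|\le1$, $|\beta|\le\beta_0$. They are disjoint open sets which contain the top and the bottom side respectively. Hence their complement contains a compact connected set $\mathcal C$ which meets both sides $\zeta=\pm1$. Every solution with parameters in $\mathcal C$ satisfies \eqref{lin}.

Suppose that all these solutions exist on $[0,2]$. Then the increment of $\arg q(t)$ over $[1-d,1+d]$ is a continuous function on $\mathcal C$. For small $\delta$, \eqref{lin} and \eqref{wind} show that it is close to $-\pi/2$ when $\zeta=1$, and close to $\pi/2$ when $\zeta=-1$. So it vanishes at some point of $\mathcal C$, and there $q(1+d)/q(1-d)>0$.

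On the other hand, this ratio is close to $(1+i\zeta)/(-1+i\zeta)$. That number has modulus one and nonpositive real part, which is a contradiction. Hence one of the solutions has $T_+\le2$. This proves (b). \qed

\end{document}
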